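# Asymptotically mean stationary point processes through queues in series: a complete dichotomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** A point process on $\mathbb R$ is sent through a long series of single-server queues with i.i.d. nonconstant service times $S$ of finite mean $\mu$. The limit of the departure process is determined for every service law and every asymptotically mean stationary input with finite mean spacing greater than $\mu$. If $\int_0^\infty x^{1/3}\,\mathbb P(S>x)^{2/3}\,dx$ is finite, the queue has exactly one ergodic fixed point for each mean spacing $\alpha>\mu$, and this fixed point attracts all inputs with that mean spacing. This includes the full conjecture of Mairesse and Prabhakar. If the integral diverges, which can happen with finite variance, there is no fixed point for any $\alpha\in(\mu,\infty)$. The stream then condenses. A typical customer sees a server that never idles, whereas an observer at a typical time sees no departures at all with probability $1-\mu/\alpha$.

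## 1. Introduction

A point process on $\mathbb R$ can be averaged over time or over its events. Nieuwenhuis [15] showed that the two resulting notions of asymptotic mean stationarity (AMS) agree, and that an AMS process, seen from one of its events, is absolutely continuous with respect to its event-stationary limit. AMS processes are therefore natural inputs for a queue. This paper asks what happens to them when they pass through many queues.

Burke [5] showed that an exponential server maps a Poisson process to a Poisson process, and Mountford and Prabhakar [14] showed that this fixed point is attractive. Mairesse and Prabhakar [12] asked whether fixed points exist for an arbitrary service law of finite mean $\mu$. Assuming
$$\int_0^\infty \mathbb P(S>x)^{1/2}\,dx<\infty, \tag{1.1}$$
they found ergodic fixed points for an unbounded set of mean spacings, and conjectured that this set is $(\mu,\infty)$. Prabhakar [17] studied attraction to a fixed point that is assumed to exist.

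Existence is tied to differentiability of the shape function of last-passage percolation; see Georgiou, Rassoul-Agha and Seppäläinen [8]. Janjigian, Rassoul-Agha and Seppäläinen [10], adapting a first-passage argument of OpenAI [16], recently proved differentiability when $S$ has a moment of order greater than four. This yields the conjecture for such laws.

We answer the question for every service law. The answer depends on the following condition, which is weaker than (1.1):
$$\int_0^\infty x^{1/3}\,\mathbb P(S>x)^{2/3}\,dx<\infty. \tag{1.2}$$

- If (1.2) holds, there is exactly one ergodic fixed point for each mean spacing $\alpha\in(\mu,\infty)$. It is mixing, and it attracts every input with mean spacing $\alpha$.
- If (1.2) fails, there is no ergodic fixed point for any such $\alpha$. For every AMS input, the idle times at the $n$th station tend to zero in probability. The event and time descriptions of the stream then have limits that no longer correspond to each other.

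Condition (1.2) is the criterion for linear growth of last-passage times. The sharp growth criterion is due to Baslingker, Spivak and Virág [3, 4], following Martin [13] and Ganguly, Ginsburg and Nam [7]. Neither half of the dichotomy follows from it directly. For existence, corners of the shape function must be excluded when nothing beyond its finiteness is assumed. For non-existence, superlinear growth only says that a fixed point would have infinite mean sojourn time, and that is automatic when $S$ has infinite variance. We show that a fixed point would force sums of sojourn times to grow superlinearly and yet regularly. Such behaviour is impossible for a stationary sequence, a principle that goes back to Chow and Robbins [6] and Aaronson [1].

Section 2 reviews stationary queues in series. Section 3 contains growth estimates. Section 4 excludes corners under (1.2), and Section 5 deduces existence and attraction. Section 6 proves non-existence. Section 7 treats condensation and states the dichotomy for AMS inputs.

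### Basic notations

The service times $S(i,n)$, $(i,n)\in\mathbb Z^2$, are independent copies of a nonconstant variable $S\ge0$ with mean $\mu<\infty$. Here $i$ is the customer and $n$ is the station, or *row*. A *path* takes steps $(1,0)$ and $(0,1)$, and its *weight* is the sum of the service times on it. The largest weight of a path from $x$ to $y$ is $G(x,y)$.

An *input with mean spacing* $\alpha\in(\mu,\infty)$ is a nondecreasing sequence $(T_i)_{i\in\mathbb Z}$ with $T_i/i\to\alpha$ as $i\to-\infty$. Random inputs are independent of the service times in rows $n\ge1$, and are called *stationary* if their spacings are. With first-come-first-served stations, the departure epochs are $D(i,0)=T_i$ and
$$D(i,n)=\max_{j\le i}\{T_j+G((j,1),(i,n))\},\qquad n\ge1; \tag{1.3}$$
see [2, 9, 11]. The maximum is attained, by Corollary 3.3 below. Spacings and sojourn times are
$$I(i,n)=D(i,n)-D(i-1,n),\qquad J(i,n)=D(i,n)-D(i,n-1).$$
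A stationary law for $I(\cdot,0)$ is a *fixed point* if $I(\cdot,1)$ has the same law. The constants $c,C>0$ may change from line to line.

## 2. Stationary queues in series

This section collects standard facts; compare [2, 8, 12]. Formula (1.3) gives
$$D(i,n)=\max\{D(i-1,n),D(i,n-1)\}+S(i,n), \tag{2.1}$$
or equivalently
$$\begin{aligned}I(i,n)&=S(i,n)+(I(i,n-1)-J(i-1,n))^+,\\ J(i,n)&=S(i,n)+(J(i-1,n)-I(i,n-1))^+.\end{aligned} \tag{2.2}$$
Increasing the input spacings decreases all sojourn times and increases all output spacings.

A finite solution of (2.2) satisfies $I(i,n)-I(i,n-1)=J(i,n)-J(i-1,n)$, so it comes from a function $D$. If the array is stationary in $i$ and $J(\cdot,n)$ is finite, summing this identity shows that rows $n-1$ and $n$ of $I$ have the same ergodic average. In particular, stations preserve the mean spacing of a stationary input.

To *trace back* from $(i,n)$, step to $(i-1,n)$ if $D(i-1,n)>D(i,n-1)$, and to $(i,n-1)$ otherwise. If the row averages of $I$ exceed $\mu$, the trace cannot remain in one row forever. It therefore reaches row $0$, at an *exit index* $j$. Thus any such solution of (2.1) satisfies (1.3) with $T_i=D(i,0)$, and the exit index is a maximizer.

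An *equilibrium* is a $\mathbb Z^2$-stationary array $(S,I,J)$ of finite variables that satisfies (2.2), with $S$ having the given i.i.d. law. Almost every ergodic component of an equilibrium is an equilibrium, because the law of $S$ is ergodic. In an ergodic equilibrium, all row averages of $I$ equal $\mathbb EI$ and all column averages of $J$ equal $\mathbb EJ$. By Kolmogorov extension and ergodic decomposition, an ergodic fixed point with mean $\alpha$ produces an ergodic equilibrium with $\mathbb EI=\alpha$.

For a stationary input with mean spacing $\alpha$, average the laws of the arrays $(S,I,J)(\cdot,n+\cdot)$ over intervals of $n$ whose lengths tend to infinity. A subsequential weak limit, with $J$ allowed to be infinite, is called a *limit array*. It is $\mathbb Z^2$-stationary, satisfies (2.2), and has $\mathbb EI\le\alpha$. Its row $I(\cdot,0)$ is independent of the service times in rows $n\ge1$.

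Finally, Kingman's theorem gives the concave *shape function*
$$\gamma(x)=\lim_{n\to\infty} n^{-1}G((0,0),(\lfloor xn\rfloor,n))\in(0,\infty],\qquad x\ge0.$$
It satisfies $\gamma(x)=x\gamma(1/x)$ for $x>0$. Since $S\ge0$, the convergence is a.s. uniform on compact intervals on which $\gamma$ is finite and continuous.

## 3. Weight collected from many scales

Estimates of the following type are due to [3, 4], and the insertion scheme in Lemma 3.2 goes back to [7]. We prove the anisotropic forms needed later.

A site has *level* $k\ge0$ if its weight lies in $[2^k,2^{k+1})$. Let $p_k$ be the probability of this event, and put
$$s_k=2^kp_k^{1/2},\qquad \sigma_{l,m}=\Big(\sum_{k=l}^m s_k^{4/3}\Big)^{3/4},\qquad \mu_{l,m}=\sum_{k=l}^m2^kp_k,\qquad \sigma_m=\sigma_{0,m}.$$
Since $p_k^{2/3}\le\mathbb P(S\ge2^k)^{2/3}\le\sum_{l\ge k}p_l^{2/3}$, condition (1.2) is equivalent to $\sigma_\infty<\infty$. Also,
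$$\sum_{k=l}^m s_k^2\le\sigma_{l,m}^2,\qquad \mu_{l,m}\le\sigma_{l,m}\,\mathbb P(S\ge2^l)^{1/2}. \tag{3.1}$$
In particular, (1.2) implies $\mathbb ES^2<\infty$.

A *$(j,h)$-chain* is a lexicographically increasing sequence of sites such that the polygon starting at the origin and visiting them in order has horizontal variation at most $j$ and vertical variation at most $h$. The constants in the next two lemmas are absolute.

**Lemma 3.1.** *Let $j,h\ge1$ and $x\ge0$. With probability at least $1-e^{-x}$, on every $(j,h)$-chain the sites with level in $[l,m]$ have total weight at most*
$$C\big(\sigma_{l,m}\sqrt{jh}+\mu_{l,m}(j+h)+2^m(1+x)\big).$$

*Proof.* We use the ordering only in that it is determined by the set of sites, so we may assume $j\ge h$. Divide the two coordinates by $j$ and $h$. Let $P_k$ be the closed polygon through the origin and the chain sites with level in $[k,m]$. Its length $|P_k|$ is at most $4$. Put $\delta_k=|P_k|-|P_{k+1}|\ge0$, so that $\sum\delta_k\le4$. Let $q_k$ be the number of chain sites of level $k$.

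We claim that, given $P_{k+1}$, the number of possible $P_k$ with $q_k=q\ge1$ and $\delta_k\le\delta\le4$ is at most
$$\big(Cj/q+Cjh\sqrt\delta/q^2\big)^q. \tag{3.2}$$
Parametrize $P_k$ by arc length as $\zeta$. Let $\tilde\zeta$ interpolate $\zeta$ affinely between the vertices of $P_{k+1}$. An arc of length $a$ with chord $b$ contributes $a-b^2/a\le2(a-b)$ to $\int|\zeta'-\tilde\zeta'|^2$. Hence $\zeta-\tilde\zeta$ has total variation at most $\sqrt{8\delta}$.

Put $\rho=\max(\sqrt\delta/q,1/j)$. Since $q\le3j$, we have $\rho q\le3$. For each new site, record the arc-length position of $\tilde\zeta$ along $P_{k+1}$ and the vector $\zeta-\tilde\zeta$, both rounded to mesh $\rho$. The positions form a monotone sequence, for which there are at most $(C/(\rho q))^q$ possibilities. The rounded vectors have total variation at most $Cq\rho$, which leaves $C^q$ possibilities. Given the record, each site lies in a known disc of radius $C\rho$, and this disc contains at most $C\rho j(1+\rho h)$ sites. This proves (3.2).

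Put $n_k=1+\lfloor C'(jp_k+(jhp_k)^{1/2}\delta_k^{1/4})\rfloor$, with $C'$ large. By (3.2), the number of insertions with $q_k=q$ and $n_k=n$, multiplied by $p_k^q$, is at most
$$(y+y^2)^q\le e^{n-3q},\qquad y=n/(100q).$$
The bound $e^{n-3q}$ also holds for $q=0$. Let $Z_k$ be the sum of $\exp\sum_{i=k}^m(q_i-3n_i)$ over all chains whose sites all have level in $[k,m]$. Then
$$\mathbb EZ_k\le\Big(\sum_{q\ge0,\,n\ge1}e^{-2q-2n}\Big)^{m-k+1}\le2^{-(m-k+1)}.$$
So $\sum_kZ_k\le e^x$ with probability at least $1-e^{-x}$. On this event, every chain satisfies $q_k\le x+3\sum_{i=k}^mn_i$ for every $k$. Multiply by $2^{k+1}$, sum over $k$, and use Hölder's inequality $\sum s_k\delta_k^{1/4}\le4^{1/4}\sigma_{l,m}$. $\square$

For the lower bound, let $\xi_k(z)$, for $k\in[l,m]$ and $z\in\mathbb Z^2$, be independent Bernoulli variables with means $p_k$. Put $\xi(z)=\max_k2^k\xi_k(z)$. By the union bound, $S$ stochastically dominates $\xi$.

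**Lemma 3.2.** *Let $v\in\mathbb R$, $0<r\le1$ and $N\ge1$. With probability at least $c$, there is a piecewise linear function $F$ on $[0,N]$, with $F(0)=0$ and slopes in $[v,v+r]$, whose graph passes through sites, other than the origin, of total $\xi$-weight at least*
$$c\,\sigma_{l,m}N\sqrt r-C(\mu_{l,m}N+2^m).$$

*Proof.* Ignore levels with $p_k=0$. Put $\theta_k=(s_k/\sigma_{l,m})^{2/3}$ and $\lambda_k=(p_k\theta_kr)^{1/2}$. Then $\sum\theta_k^2=1$ and $\sum2^k\lambda_k=\sigma_{l,m}\sqrt r$. Let $\ell_k$ be the power of $4$ in $[64/\lambda_k,256/\lambda_k)$.

Discard the levels with $\ell_k>N$ or $\lambda_k<p_k$. Among the remaining levels that share a value of $\ell_k$, keep only the highest. Summing over the retained levels,
$$\Lambda:=\sum 2^kN/\ell_k\ge c\,\sigma_{l,m}N\sqrt r-C(\mu_{l,m}N+2^m).$$

Start with $F(t)=(v+r/2)t$, and treat the retained levels in decreasing order of $\ell_k$. At level $k$, call an interval $[a\ell_k,(a+1)\ell_k]\subset[0,N]$, $a\in\mathbb Z$, *usable* if no previously chosen site lies above its interior and $|F'-v-r/2|\le r/4$ on it. The function $F$ is affine on such an interval. In each usable interval, look for a site $(t,z)$ with $t$ in the middle half, $|z-F(t)|\le\theta_kr\ell_k/64$ and $\xi_k(t,z)=1$. If there is one, choose one, and add to $F$ the tent on this interval that takes the graph through it.

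The tents at level $k$ have slopes at most $\theta_kr/16$ in absolute value, so $F'$ stays in $[v,v+r]$. Each tent has a derivative with mean zero on an interval where $F'$ was constant. Hence $\int(F'-v-r/2)^2\le Nr^2/256$ at every stage, and the slope condition excludes length at most $N/16$. Previously chosen sites exclude length at most $N(1/4+1/16+\cdots)=N/3$. The intervals cover length at least $N/2$, so the usable ones cover at least $N/10$.

Since $\theta_kr=\lambda_k^2/p_k\ge\lambda_k$, each search window has height at least $2$. It therefore contains at least $\theta_kr\ell_k^2/128\ge32/p_k$ sites, and each search succeeds with conditional probability at least $1/2$. The sum of $2^k$ over the chosen sites thus has mean at least $\Lambda/20$. It never exceeds $\Lambda$, so it is at least $\Lambda/40$ with probability at least $1/40$. $\square$

Define
$$U_h^\alpha=\sup_{j\ge0}\{G((-j,1),(0,h))-\alpha j\},\qquad \tau_m=2^m\,\mathbb E[S;\,S\ge2^{m+1}].$$

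**Corollary 3.3.** *For $\alpha>\mu$ there is a constant $C$, depending on $\alpha$ and the service law, such that for all $h\ge1$, $m\ge0$ and $x\ge1$,*
$$\mathbb P\big(U_h^\alpha>C((1+\sigma_m^2)h+2^mx)\big)\le Ce^{-x}+Ch2^{-m}\tau_m. \tag{3.3}$$

*Proof.* Put $\varepsilon=(\alpha-\mu)/3$, and fix $l$ so large that $\mu_{l,\infty}$ is a sufficiently small multiple of $\varepsilon$. We bound three classes of weights.

For $S'=S1_{\{S<2^l\}}$, choose $\lambda>0$ with $\rho=\mathbb Ee^{\lambda(S'-\mu-\varepsilon)}<1$. A path is specified by its numbers of sites in the $h$ rows. Summing exponential moments over all paths gives $(\sum_{a\ge1}\rho^a)^h$. So, outside an event of probability $e^{-x}$, these weights contribute at most $(\mu+\varepsilon)j+C(h+x)$ to every path.

For the levels in $[l,m]$, read paths backwards from $(0,h)$. Apply Lemma 3.1 with horizontal size $2^{m+a}$ and parameter $x+a$, for each integer $a\ge0$. Outside an event of probability $2e^{-x}$, these levels contribute at most $\varepsilon j+C((1+\sigma_m^2)h+2^mx)$, for every $j$.

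By the maximal ergodic inequality, outside an event of probability $h2^{-m}\tau_m/\varepsilon$, all weights of size at least $2^{m+1}$ in $[-j,0]\times[1,h]$ sum to at most $\varepsilon(j+1)$, for every $j$. $\square$

**Corollary 3.4.** *If (1.2) fails, then $\gamma(1)=\infty$. If (1.2) holds, then $\gamma$ is finite and continuous on $[0,\infty)$. In that case, for each $\alpha>\mu$, the variables $U_h^\alpha/h$ are tight, and the maximizers of $\gamma(x)-\alpha x$ form a nonempty compact interval $M(\alpha)\subset(0,\infty)$.*

*Proof.* Lemma 3.2 with $v=0$ and $r=1$ gives $\gamma(1)\ge c\sigma_m-C\mu$ for all $m$.

Under (1.2), take $2^m\asymp h$ in (3.3). Since $\mathbb ES^2<\infty$, we have $\tau_m\to0$, and tightness follows. Thus $\mu(1+x)\le\gamma(x)\le\alpha x+C(\alpha)$ for every $\alpha>\mu$. So $\gamma(x)/x\to\mu$ as $x\to\infty$, and by symmetry $\gamma(0+)=\mu=\gamma(0)$.

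Choosing the better of two adjacent columns in each block of $h$ rows gives $\gamma(1/h)\ge\mu+ch^{-1/2}$, by the central limit theorem. Hence $\gamma'(0+)=\infty$, and the last assertion follows. $\square$

## 4. Absence of corners

**Theorem 4.1.** *If (1.2) holds, then $\gamma$ is differentiable on $(0,\infty)$.*

The proof occupies this section. At a corner, slow sideways motion in one direction costs nothing relative to one of the two tangents. A path could therefore collect any gain that is available in a strip with fixed positive probability, so such gains must be rare. Losses do occur, and the corner makes it expensive to avoid them. We will deduce that all long paths fall short of the growth rate.

For $x=(i,n)$, call $t(x)=i+n$ the *time* of $x$. It suffices to show that the concave function $g(v)=(1-v)\gamma(v/(1-v))$ is differentiable on $(0,1)$. Suppose that it has a corner at $v$. After multiplying $S$ by a constant, we may write $g'(v-)=\beta+1$ and $g'(v+)=\beta-1$. Then $\phi(r)=g(v+r)-g(v)-\beta r$ satisfies
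$$\phi(r)\le-|r|,\qquad \phi(r)=-|r|+o(r)\quad(r\to0). \tag{4.1}$$

Put $u(x)=i-vt(x)$. For a path $\pi$ from $x$ to $y$, let $|\pi|=t(y-x)$ be its duration and $\Delta(\pi)=u(y-x)$ its displacement. Define
$$X(\pi)=\sum_{z\in\pi\setminus\{x\}}S(z)-g(v)|\pi|-\beta\Delta(\pi),\qquad Y(\pi)=X(\pi)+|\Delta(\pi)|.$$
The function $X$ is additive under concatenation. Let $X(x,y)$ be its maximum over paths from $x$ to $y$.

Fix an integer $K_0\ge2/\min(v,1-v)$, and put $C_0=g(v)+|\beta|$. Then
$$\text{$x$ and $y$ are joined by a path if } t(y-x)\ge K_0|u(y-x)|,\quad\text{and always } X(\pi)\ge-C_0|\pi|. \tag{4.2}$$
In the cone $t(y)\ge K_0|u(y)|$, superadditivity and Section 2 give
$$\mathbb EX(0,y)\le-|u(y)|,\qquad X(0,y)=t(y)\,\phi\big(u(y)/t(y)\big)+o(t(y))\quad\text{a.s., uniformly.} \tag{4.3}$$

Define the box
$$B(x,m,a)=\{y:\ 0\le t(y-x)\le m,\ |u(y-x)|\le a\}.$$
A *crossing* is a path in the box with duration $m$. Below, $w$ tends to infinity through the powers of $2$.

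### Gains in a strip

**Lemma 4.2.** *Fix $A\ge1$ and $\eta>0$. Uniformly in $m$, the probability that $B(0,m,Aw)$ has a crossing with $Y\ge\eta w$ tends to zero.*

*Proof.* Suppose that, for arbitrarily large $w$ and some $m=m(w)$, a crossing with $X+\Delta\ge\eta w$ exists with probability at least $\delta>0$. The case of $X-\Delta$ is the same, with negative offsets. By (4.1), choose an integer $K\ge5AK_0$ such that
$$\phi(r)+r\ge-\eta\delta r/(10A)\qquad\text{for }0\le r\le5A/K.$$

For $k\ge1$, take a site $z_k$ with $t(z_k)=kKw$ and $|u(z_k)-3kAw|\le1$. The boxes $B(z_k,m,Aw)$ are disjoint. Let $\kappa$ be the index of the first one containing a crossing with $X+\Delta\ge\eta w$, and let this crossing run from $x$ to $y$. Then $\mathbb P(\kappa>k)\le(1-\delta)^k$, and $u(x)$ and $u(y)$ lie in $(0,5\kappa Aw]$.

For each fixed $k$, (4.3) shows that on $\{\kappa=k\}$,
$$X(0,x)+u(x)\ge-\eta\delta kw/2-o(w).$$
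The left side is always at least $-C_0\kappa Kw$. By the geometric tail of $\kappa$, its mean is therefore at least $-\eta w/2-o(w)$. So, for large $w$, an optimal path to $x$ followed by the crossing has $\mathbb E[X+\Delta]>0$.

This path is determined by the weights up to the stopping time $t(y)=\kappa Kw+m$, which has finite mean. Repeat the construction from $y$, and so on. The strong law gives an infinite path with $(X+\Delta)/|\pi|$ tending to a positive limit along endpoints in the cone. This contradicts (4.1) and (4.3). $\square$

Let the integer $A\ge1$ and the number $\delta\in(0,1)$ be fixed; they will be chosen in Lemma 4.5. Call $B(x,m,Aw)$ *open* if it has a crossing with $X\ge-w$ whose two endpoints have $u$-coordinates within $w$ of $u(x)$. Let $L=L(w)$ be the least $m$ for which the box is open with probability less than $\delta$, with $L=\infty$ if there is none.

**Lemma 4.3.** *There are integers $C_1$ and $C_2$, independent of $A$ and $\delta$ and with $C_2$ a power of $2$, such that:*

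*(a) for every fixed $A'$, uniformly in finite $m\le L$, the probability that some path in $B(0,m,A'w)$ has $Y\ge C_1w$ tends to zero;*

*(b) $L<\infty$ for large $w$, $L/w\to\infty$, and $Lw\,\mathbb P(S\ge C_2w)\to0$.*

*Proof.* (a) We argue as in Ottaviani's inequality, once at each end. Put $C'=2C_0K_0+3$, take $C_1\ge2C'+1$, and let $p$ be the probability in question.

Stop at the first time at which such a path ends, say at $y$. Take $y'$ with $t(y'-y)=2K_0w$ and $|u(y'-y)|\le1$. Since $m-t(y)<L$, the box $B(y',m-t(y),Aw)$ is open with conditional probability at least $\delta$. If it is open, join $y$ to its crossing by (4.2). This lowers $Y$ by at most $C'w$.

Thus, with probability at least $\delta p$, some path starts in the original box before time $m$, ends at time $m+2K_0w$, stays in a fixed strip $|u|\le Cw$, and has $Y\ge(C_1-C')w$. The latest starting time $s$ of such a path is determined by the weights after time $s$. Extend this path backwards in the same way, using a box of duration $s<L$ that starts at time $-2K_0w$.

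With probability at least $\delta^2p$ we obtain a crossing with $Y\ge w$ of a fixed box of duration $m+4K_0w$ and width $O(w)$. By Lemma 4.2, $p\to0$.

(b) Choose $a<\mu\le g(v)$ with $\mathbb P(S\le a)>0$. Suppose that $L=\infty$ for a large $w$. As $m\to\infty$, with probability tending to one, $B(0,m,Aw)$ contains a time stretch of any prescribed length in which all weights are at most $a$. Every crossing has arbitrarily negative $X$ on this stretch. By (a), with probability at least $1-\delta/2$, its other two parts each have $X\le C_1w$. So the box is open with probability less than $\delta$ for large $m$, a contradiction.

Next fix $K$ and let $m\le Kw$. Cut the staircase $i=\lfloor vt\rfloor$, $0\le t\le m$, into at most $2K+1$ pieces of duration at most $w/2$. Replace each piece by an optimal path between its ends. The result stays in $|u|\le w$. By (4.2) and (4.3), it has $X\ge-w$ with probability tending to one, uniformly in $m$. Hence $L/w\to\infty$.

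For the last assertion, take $C_2\ge C_1+1$ and apply (a) to paths of one step. $\square$

### Large service times

Define $l$ by $2^l=C_2w$, and call a weight *large* if it is at least $2^l$.

**Lemma 4.4.** *The quantity $H=\sigma_{l,\infty}\sqrt{L/w}$ tends to zero.*

*Proof.* Let $S^\circ$ be an i.i.d. array with the law of $S$ conditioned on $S<2^l$. Define $X^\circ$ like $X$, with $S^\circ$ in place of $S$ and the same centring. By Lemma 4.3(b), on any $O(Lw)$ sites the laws of $S$ and $S^\circ$ differ by $o(1)$ in total variation.

We first claim that there is $C_4$ with the following property. For every $\varepsilon>0$ there is $K$ such that, for large $w$,
$$\mathbb EX^\circ(0,y)\ge-(1+\varepsilon)u(y)-C_4w\big(1+t(y)/L\big)\qquad\text{if }0\le u(y)\le t(y)/(2K). \tag{4.4}$$

Suppose first that $y$ can be reached from $0$, with $m=t(y)\le L$ and $|u(y)|\le2w$. Put $K_1=7AK_0$. For $1\le k\le m/(2K_1w)$, consider the boxes $B(z_k,m-2kK_1w,Aw)$, where $t(z_k)=kK_1w$ and $|u(z_k)-3kAw|\le1$. They are disjoint, and each is open for $S^\circ$ with probability at least $\delta/2$. If one of the first $k$ is open, (4.2) gives
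$$X^\circ(0,y)\ge-w-2C_0kK_1w.$$
The same bound is automatic if $2kK_1w>m$. It therefore fails with probability at most $(1-\delta/2)^k$. So $\mathbb EX^\circ(0,y)\ge-C_4w$, where $C_4$ does not depend on $w$.

Now take a site $e$ with $t(e)=Kw$ and $w\le u(e)\le w+1$. If $K\ge2K_0$ is large, (4.1)–(4.3) give $\mathbb EX^\circ(0,e)\ge-(1+\varepsilon)u(e)$ for large $w$. For $y$ as in (4.4), first make $\lfloor u(y)/u(e)\rfloor$ moves by $e$, which takes at most half the time. Then cut a straight staircase to $y$ into at most $1+t(y)/L$ pieces of the kind just treated. This proves (4.4).

Fix $R\ge1$, and put $\varepsilon=1/R$ and $r=Rw/L$, so that $r\to0$. Choose $l'>l$, with $l'-l$ constant, such that $2^{l'}\ge4C_4w$. Take the array $\xi$ for the levels $[l',m]$, independent of $S^\circ$. We have $S^\circ+\xi/2\le\max(S^\circ,\xi)$. The latter variable is stochastically dominated by $S$, because $\xi$ is and $\mathbb P(\xi=0)\ge\mathbb P(S<2^l)$.

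Apply Lemma 3.2 in the coordinates $(t,i)$. It selects sites, as a function of $\xi$, whose successive differences satisfy $0\le u\le rt$. Their total $\xi$-weight $\Gamma$ satisfies
$$\mathbb E\Gamma\ge c\,\sigma_{l',m}N\sqrt r-C(\mu_{l',m}N+2^m),$$
and there are at most $\Gamma/(4C_4w)$ of them. Take $y$ with $t(y)=2N$ and $rN\le u(y)\le rN+1$. Join the origin, the selected sites and $y$ by $S^\circ$-optimal paths. For large $N$, (4.3) and (4.4) give
$$0\ge\mathbb EX(0,y)+u(y)\ge\tfrac14\mathbb E\Gamma-\varepsilon(rN+1)-C_4w(1+2N/L).$$
Divide by $N$, let $N\to\infty$, and then let $m\to\infty$:
$$c\,\sigma_{l',\infty}\sqrt r-C\mu_{l',\infty}\le(1+2C_4)\,w/L.$$
By (3.1) and Lemma 4.3(b), $\mu_{l',\infty}\le\sigma_{l',\infty}(Lw)^{-1/2}$, which is negligible compared with the first term. Hence
$$\limsup\sigma_{l',\infty}\sqrt{L/w}\le C(1+2C_4)/\sqrt R,$$
and $R$ is arbitrary. Each of the boundedly many levels $k\in[l,l')$ has $s_k^2L/w\le CLwp_k\to0$. $\square$

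### Losses along every path

Let $\hat X$ and $\hat Y$ be $X$ and $Y$ computed with all large weights replaced by zero.

**Lemma 4.5.** *The constants $A$, $\delta$ and $\theta\ge1$ can be chosen so that the following holds for large $w$ and all $N$, with probability at least $1-e^{-N}$. Every path $\pi$ from the origin with duration $NL$ can be cut into $\ell\ge N$ pieces, on each of which $u$ oscillates by at most $2Aw$, such that*
$$\hat X(\pi)\le-w\ell/\theta.$$

*Proof.* Put $C_3=C_1+C_2+1$, $a=2C_1+C_3+6$ and $A=a+1$. At times that are multiples of $L$, call the sites with $i\in w\mathbb Z$ *centres*.

Consider a path of duration $L$ that starts at time $0$ with $|u|\le w/2$. Cut it successively, completing a piece as soon as that piece has $|\Delta|\ge aw$ or $\hat Y\ge C_1w$. In the latter case, call the piece *rich*. A rich piece has $\hat X\le C_3w$, because no step carries a large weight. Any other completed piece has $\hat X\le(C_1-a)w$. The final, possibly trivial, incomplete piece has $\hat X\le C_1w$.

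Let $r$ be the number of completed pieces, and put $V=\hat X/w+2r$. Always $V\le(C_3+2)r+C_1$. If $r\ge1$ and at most half of the completed pieces are rich, the choice of $a$ gives $V\le-2$.

Let $p$ be the probability in Lemma 4.3(a) with $m=L$ and $A'=a+2$. The probability that some path has $r$ completed pieces, more than half of them rich, is at most
$$\big(2(2a+5)\sqrt p\,\big)^r.$$
To see this, assign to each piece the centre $z$ at time $0$ whose $u$-coordinate is nearest to that of its start. The piece lies in $B(z,L,(a+2)w)$. There are at most $(2a+5)^r$ sequences of centres and $2^r$ choices of the rich pieces. For each choice, stop successively at the earliest completion of a path with $Y\ge C_1w$ in the prescribed box, starting no earlier than the previous stop. Each stage succeeds with conditional probability at most $p$.

A path with $r=0$ is a crossing of $B(0,L,Aw)$. With probability at least $1-\delta-o(1)$, this box is not open and, by Lemma 4.2, has no crossing with $Y\ge w/4$. On this event, either the path ends in $|u|\le w$ and has $X<-w$, or it has $|\Delta|\ge w/2$. In both cases $V\le-1/4$.

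Let $Z$ be the maximum of $V$ over all these paths. For fixed $\theta$, we have shown that
$$\mathbb Ee^{\theta Z}\le e^{-\theta/4}+\delta e^{\theta C_1}+e^{-2\theta}+o(1).$$
Choose $\theta$ large and then $\delta$ small, so that $3(2a+5)\,\mathbb Ee^{\theta Z}\le e^{-2}$ for large $w$. This is possible because $C_1$ and $a$ do not depend on $\delta$.

Now split a path of duration $NL$ into $N$ slabs of duration $L$, and cut it in each slab as above, with $r_1,\dots,r_N$ completed pieces. Given $r_k$ and the centre nearest to the start of slab $k$, there are at most $(2a+5)(r_k+1)$ possibilities for the next centre. Different slabs are independent, so
$$\mathbb E\max_\pi\exp\theta\Big(\frac{\hat X(\pi)}w+\sum_kr_k\Big)\le\Big(\mathbb Ee^{\theta Z}\sum_{r\ge0}(2a+5)(r+1)e^{-\theta r}\Big)^N\le e^{-2N}.$$
Markov's inequality gives the assertion, with $\ell=N+\sum r_k$. $\square$

*Proof of Theorem 4.1.* Fix a large $w$ and let $N\to\infty$. Let $\pi$ be an optimal path from the origin to a site with $t=NL$ and $|u|\le1$. By (4.3), $X(\pi)=o(N)$. By Lemma 4.5, with probability tending to one, the total $\Gamma=X(\pi)-\hat X(\pi)$ of its large weights satisfies
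$$\Gamma\ge w\ell/(2\theta)\ge wN/(2\theta). \tag{4.5}$$

The number $q$ of large weights on $\pi$ is at most $\Gamma/w$. In the coordinates $(t,\,i-\lfloor vt\rfloor)$, their sites form a chain. Its vertical variation is at most $2Aw(\ell+q)+q$, and also at most $NL$. Let $h$ be the least number of the form $2^kwN$, $k\ge0$, that bounds this variation. By (4.5), $h\le C_5\Gamma$, with $C_5$ independent of $w$ and $N$. The sites form an $(hL/w,h)$-chain, and the number of possible values of $h$ is bounded independently of $N$.

Since $\mathbb ES^2<\infty$, we can choose $m=m(N)$ with $2^m=o(N)$ such that, with probability tending to one, all weights within reach have level at most $m$. Apply Lemma 3.1 to each possible $h$, with $x\to\infty$ and $2^mx=o(N)$. Using $\mu_{l,\infty}\le\sigma_{l,\infty}(Lw)^{-1/2}$, we obtain
$$\Gamma\le CHh+o(N)\le CC_5H\,\Gamma+o(N).$$
By Lemma 4.4, $CC_5H<1/2$ for large $w$. This contradicts (4.5). $\square$

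## 5. Existence of attracting fixed points

Once corners are excluded, the compactness and path-crossing methods of [8, 12] apply. We give the details, since those papers assume more than (1.2).

**Theorem 5.1.** *Suppose that (1.2) holds, and let $\alpha\in(\mu,\infty)$. There is a mixing fixed point $\nu_\alpha$ with mean $\alpha$. For every input with mean spacing $\alpha$, the law of $I(\cdot,n)$ converges weakly to $\nu_\alpha$. In particular, $\nu_\alpha$ is the only ergodic fixed point with mean $\alpha$.*

*Proof.* Fix an input with mean spacing $\alpha$ and a customer $i$. Tightness of $U_n^{\alpha_1}/n$, for some $\alpha_1\in(\mu,\alpha)$, shows that $|j|/n$ is tight for the maximizers $j$ in (1.3). Local uniform convergence to $\gamma$ then gives, in probability,
$$\operatorname{dist}(-j/n,M(\alpha))\to0,\qquad D(i,n)/n\to\gamma(x)-\alpha x\quad(x\in M(\alpha)). \tag{5.1}$$

*Existence.* Take a limit array for the input $T_i=\alpha i$, averaging over stations $1,\dots,n$. Fix $x\in M(\alpha)$. For every $b$,
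$$\frac1n\sum_{k=1}^n\mathbb E[J(0,k)\wedge b]\le\mathbb E[(D(0,n)/n)\wedge b].$$
By (5.1), the limit array has $\mathbb EJ\le\gamma(x)-\alpha x$. So it is an equilibrium, and $x\,\mathbb EI+\mathbb EJ\le\gamma(x)$.

In an ergodic component, denote the means of $I$ and $J$ by $\alpha'$ and $\beta'$. By (2.1),
$$D(\lfloor yn\rfloor,n)-D(0,0)\ge G((1,1),(\lfloor yn\rfloor,n)).$$
Hence $\alpha'y+\beta'\ge\gamma(y)$ for all $y>0$. Averaging over components forces equality at $y=x$ in almost every component. The line $\alpha'y+\beta'$ then supports $\gamma$ at $x$, so Theorem 4.1 gives $\alpha'=\gamma'(x)=\alpha$.

The rows of the limit array therefore have average $\alpha$ almost surely. By Section 2, the law $\nu_\alpha$ of $I(\cdot,0)$ is a fixed point.

*Attraction.* Consider two inputs with mean spacings $\alpha<\alpha'$ and the same service times. By Theorem 4.1, $M(\alpha')$ lies strictly to the left of $M(\alpha)$. Let $j$ be a maximizer for $D(i,n)$, and $j'$ a maximizer for $D'(i-1,n)$. By (5.1), $j\le j'$ with probability tending to one.

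Write $G_{j,i}=G((j,1),(i,n))$. If $j\le j'$, the optimal paths for $G_{j,i}$ and $G_{j',i-1}$ meet. Exchanging their final parts gives the middle inequality in
$$I(i,n)\le G_{j,i}-G_{j,i-1}\le G_{j',i}-G_{j',i-1}\le I'(i,n).$$

Let $I^\beta$ denote the spacings produced by $T_i=\beta i$. For any input with mean spacing $\alpha$, with probability tending to one,
$$I^{\alpha-\varepsilon}(i,n)\le I(i,n)\le I^{\alpha+\varepsilon}(i,n).$$
By Section 2, the difference between the outer terms is nonnegative and has mean $2\varepsilon$. Hence $I(i,n)-I^\alpha(i,n)\to0$ in probability. This applies also to an input with law $\nu_\alpha$, whose output has law $\nu_\alpha$ at every station. Convergence follows.

Finally, $I^\alpha(\cdot,n)$ is a factor of an i.i.d. sequence, so it is mixing. It is jointly stationary with a sequence of law $\nu_\alpha$, and approximates it in probability at each coordinate. Testing against bounded Lipschitz functions of finitely many coordinates shows that $\nu_\alpha$ is mixing. $\square$

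## 6. Non-existence of fixed points

**Theorem 6.1.** *If (1.2) fails, there is no ergodic equilibrium with $\mu<\mathbb EI<\infty$. In particular, there is no ergodic fixed point with mean in $(\mu,\infty)$.*

No integrability of the sojourn times is assumed.

*Proof.* Suppose that such an equilibrium exists, with $\mathbb EI=\alpha$. We have $\sigma_m\to\infty$. Since $\mu<\infty$, we also have $\sigma_m^2+\tau_m=o(2^m)$.

Put $V_h=D(0,h)-D(0,0)=\sum_{n=1}^hJ(0,n)$ and $U_h=U_h^{(\mu+\alpha)/2}$. By (1.3) and the ergodic theorem in row $0$, there is a finite random variable $Z$ such that, for all $h\ge1$ and $j\ge0$,
$$G((-j,1),(0,h))-2\alpha j-Z\le V_h\le U_h+Z. \tag{6.1}$$

*Step 1: no single scale dominates.* We show that
$$\tau_m=o(\sigma_m^2),\qquad \max_{k\le m}s_k=o(\sigma_m). \tag{6.2}$$
Take $h=\lfloor c2^m/(\sigma_m^2+\tau_m)\rfloor$, with $c$ small. By (3.3) and (6.1), there is an integer $b\ge1$ such that $\mathbb P(V_h\le2^{m+b})\ge1/2$ for all large $m$.

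Fix $\varepsilon>0$. By stationarity and the ergodic theorem, with probability tending to one, both rows $n=0$ and $n=h$ satisfy
$$|D(i,n)-D(0,n)-\alpha i|\le\varepsilon i+2^m\qquad\text{for all }i\ge0.$$
Put $y=2^{m+b+1}$. With probability at least $1/3$, we therefore have
$$S(i,n)\le D(i,h)-D(i,0)\le y+2\varepsilon i\qquad\text{for all }i\ge0,\ 1\le n\le h.$$
By independence of the service times, this probability is at most $\exp(-h\,\mathbb E(S-y)^+/(2\varepsilon))$. Since $\varepsilon$ is arbitrary, $h\,\mathbb E(S-y)^+\to0$.

With $m'=m+b+1$, this gives $\tau_{m'}=o(\sigma_m^2+\tau_m)$. By (3.1), $\tau_m\le\tau_{m'}+\sigma_{m'}^2$. The first part of (6.2) follows. The second follows from $s_{k+1}^2\le2\tau_k$ and $\sigma_m\to\infty$.

*Step 2: an upper bound at all scales simultaneously.* For given $m$, put $h_k=\lfloor2^k/\sigma_m^2\rfloor$. We show that, for some constant $C_6$,
$$\mathbb P\big(V_h\le C_6\sigma_m^2h\ \text{ for all }1\le h\le h_m\big)\to1. \tag{6.3}$$
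For $k\le m$, let
$$q_k=\sigma_m^{-2}\sum_{l\ge0}s_l^2\,2^{-|k-l|}.$$
The terms with $l>m$ contribute at most $2^{k-m}\tau_m/\sigma_m^2$. Subadditivity of $x^{4/5}$, the identity $\sum_{l\le m}(s_l/\sigma_m)^{4/3}=1$ and (6.2) give
$$\sum_{k\le m}q_k^{4/5}\le C\Big(\max_{l\le m}\frac{s_l}{\sigma_m}\Big)^{4/15}+C\Big(\frac{\tau_m}{\sigma_m^2}\Big)^{4/5}\to0. \tag{6.4}$$

Suppose that $\sigma_m^2\le2^k\le2^m$. Let $r$ be the largest integer in $[0,k]$ with $2^r\le q_k^{-1/10}$. Apply (3.3) with $h_k$ stations, truncation level $k-r$ and $x=2^r$. Since $\tau_{k-r}\le2^{r+1}q_k\sigma_m^2$, we obtain
$$\mathbb P(U_{h_k}>C2^k)\le Ce^{-2^r}+C4^rq_k\le Ce^{-2^k}+Cq_k^{4/5}.$$
By (6.4), the sum of these probabilities over the stated range of $k$ tends to zero.

For each $1\le h\le h_m$ there is such a $k$ with $h\le h_k$ and $2^k\le2\sigma_m^2h$. Since $U_h$ increases with $h$ and $\mathbb P(Z>\sigma_m^2)\to0$, (6.3) follows.

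*Step 3: stationarity improves the bound.* Call a row $n$ *good* if $J(0,n+1)\le\sigma_m$ and
$$D(0,n+h)-D(0,n)\le C_6\sigma_m^2h\qquad\text{for }1\le h\le h_m.$$
All rows are good with the same probability, and by (6.3) it tends to one. So the number $B$ of bad rows in $[0,h_m)$ is $o(h_m)$ in probability.

Suppose that row $0$ is good, and cut $[0,h_m]$ at the good rows. An interval of length one contributes at most $\sigma_m$ to $V_{h_m}$. An interval of length $d\ge2$ has $d-1$ bad rows in its interior, and contributes at most $C_6\sigma_m^2d\le2C_6\sigma_m^2(d-1)$. Hence $V_{h_m}\le\sigma_mh_m+2C_6\sigma_m^2B$. Therefore
$$2^{-m}V_{h_m}\to0\qquad\text{in probability.} \tag{6.5}$$

*Step 4: the lower bound.* Fix $\varepsilon>0$ and an integer $b$. By (6.2), $\sigma_{m-b}/\sigma_m\to1$. Put $j=\lfloor\varepsilon2^m\rfloor$. Apply Lemma 3.2 from the site $(-j,1)$, with the levels $[0,m-b]$ and with $N=j$, $v=0$ and $r=(h_m-1)/j$. For large $m$, with probability at least $c$,
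$$G((-j,1),(0,h_m))-2\alpha j\ge\big(c\sqrt\varepsilon-(C\mu+2\alpha)\varepsilon-C2^{-b}\big)2^m.$$
Choose $\varepsilon$ small and then $b$ large, so that the coefficient is positive. By (6.1), this contradicts (6.5). $\square$

## 7. Limits under event-shifts and time-shifts

Customer $i$ finds that station $n$ has been idle for the time $I(i,n)-S(i,n)$. We first identify the limit when there is no fixed point.

**Theorem 7.1.** *Suppose that (1.2) fails. For every stationary ergodic input with mean spacing $\alpha\in(\mu,\infty)$, the idle time $I(0,n)-S(0,n)$ tends to zero in probability.*

*Proof.* Put $e_n=\mathbb E[(I(0,n)-S(0,n))\wedge1]$. We show that the averages of $e_n$ over any intervals of diverging length tend to zero, and that $e_{n+1}-e_n\to0$. Together these imply $e_n\to0$.

Consider an ergodic component of a limit array. It has $\mathbb EI<\infty$. By (2.2), each row of $J$ is either finite everywhere or infinite everywhere. If $J$ is a.s. finite, Theorem 6.1 gives $\mathbb EI=\mu$. Otherwise, every row has an infinite row somewhere below it. On an infinite row $I=S$, and the row average $\mu$ is preserved through finite rows, so again $\mathbb EI=\mu$. Since $I\ge S$, we have $I=S$ in both cases. This proves the first assertion.

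For the second, pass the input through one additional independent station, with sojourn times $\psi_i$. The sequence $(\psi_i)$ is stationary and has integrable increments. For $s\in[0,1]$, feed the original stations with $T_i^s=T_i+s\psi_i$, a stationary input with mean spacing $\alpha$. Then
$$|e_{n+1}-e_n|\le\mathbb E|I^1(0,n)-I^0(0,n)|.$$

Let $j_s(i)$ be the exit index of the trace from $(i,n)$. Traces merge when they meet. Hence $j_s$ is nondecreasing, and traces with different exit indices are disjoint. By (1.3), $D^s(i,n)$ is convex and continuous in $s$, with subgradient $\psi_{j_s(i)}$. Thus
$$I^1(0,n)-I^0(0,n)=\int_0^1\big(\psi_{j_s(0)}-\psi_{j_s(-1)}\big)\,ds.$$
Split $\psi$ into $\psi\wedge b$ and $(\psi-b)^+$. The intervals $(j_s(i-1),j_s(i)]$ are disjoint, so stationarity gives
$$\mathbb E|\psi_{j_s(0)}-\psi_{j_s(-1)}|\le b\,\mathbb P\big(j_s(0)\ne j_s(-1)\big)+\mathbb E\big|(\psi_0-b)^+-(\psi_{-1}-b)^+\big|.$$
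The last term tends to zero as $b\to\infty$, by dominated convergence. It remains to show that, for each $s$, the probability tends to zero as $n\to\infty$.

Let $W_n$ be the weight, in rows $1,\dots,n$, of the trace from $(0,n)$. The traces from the customers $i$ with $j_s(i)\ne j_s(i-1)$ are disjoint. By stationarity,
$$\mathbb E\big[W_n;\ j_s(0)\ne j_s(-1)\big]\le n\mu.$$
On the other hand, $W_n\ge G((-n,1),(0,n))-(T_0^s-T_{-n}^s)$. By Corollary 3.4, $W_n/n\to\infty$ in probability. Hence $\mathbb P(j_s(0)\ne j_s(-1))\to0$. $\square$

Now let $P$ be the distribution of a simple point process with points $\cdots<T_0\le0<T_1<\cdots$. Let $\eta_k$ move the origin to $T_k$. The distribution $P$ is AMS if $N^{-1}\sum_{k=1}^NP\eta_k^{-1}$ converges setwise to a probability measure $P_{es}$. Let $\bar\alpha$ be the conditional mean of $T_1-T_0$ under $P_{es}$, given the invariant $\sigma$-field. By [15, Theorems 4.1 and 5.1], $P$ and $P_{es}$ agree on this $\sigma$-field, and
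$$P\eta_0^{-1}\ll P_{es}. \tag{7.1}$$

**Theorem 7.2.** *Let the input have an AMS distribution $P$ with $\mu<\bar\alpha<\infty$ almost surely.*

*(a) If (1.2) holds, there is exactly one ergodic fixed point $\nu_\alpha$ for each $\alpha\in(\mu,\infty)$, and the law of $I(\cdot,n)$ converges weakly to $\int\nu_{\bar\alpha}\,dP$.*

*(b) If (1.2) fails, there is no ergodic fixed point for any $\alpha\in(\mu,\infty)$. For each $i$, $I(i,n)-S(i,n)\to0$ in probability, so $I(\cdot,n)$ converges in law to an i.i.d. sequence of service times.*

*Proof.* By (7.1) and the ergodic theorem, $T_i/i\to\bar\alpha$ as $i\to-\infty$, $P$-a.s. For (a), condition on the input and apply Theorem 5.1.

In (b), non-existence is Theorem 6.1. Theorem 7.1 and ergodic decomposition give convergence in probability under $P_{es}$. The idle times depend on the input only through its spacings, and convergence in probability is preserved under an absolutely continuous change of measure. So (7.1) finishes the proof. $\square$

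Finally we observe the departures from a typical time. Let $\Phi_n=\sum_i\delta_{D(i,n)-D(0,n)}$, and let $\theta_y$ move the origin to $y$. For a stationary ergodic input with mean spacing $\alpha$, the Palm inversion formula defines the time-stationary departure law $Q_n$ by
$$\int F\,dQ_n=\frac1\alpha\,\mathbb E\int_0^{I(1,n)}F(\theta_y\Phi_n)\,dy. \tag{7.2}$$

**Corollary 7.3.** *If (1.2) holds, $Q_n$ converges weakly to the time-stationary law associated with $\nu_\alpha$. If (1.2) fails, it converges weakly to*
$$\frac\mu\alpha\,R+\Big(1-\frac\mu\alpha\Big)\delta_\varnothing,$$
*where $R$ is the law of the time-stationary renewal process with spacings $S$, and $\varnothing$ is the empty configuration.*

*Proof.* Take $F(\varphi)=1-\exp(-\int f\,d\varphi)$, with $f\ge0$ continuous and supported in $[-b,b]$. The inner integral in (7.2) is at most $2b$. It is a continuous function of the spacings wherever their sums diverge in both directions. So Theorem 7.2 lets us pass to the limit in (7.2). When (1.2) fails, the limit is $(\mu/\alpha)\int F\,dR$. Since $F(\varnothing)=0$, the Laplace functionals converge to those of the stated laws. $\square$

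**Remark.** At every station the mean idle time is exactly $\alpha-\mu$. When (1.2) fails, it is carried by ever rarer and longer gaps. Event averages miss these gaps, while time averages spend the fraction $1-\mu/\alpha$ inside them.

**Example 7.4.** If $\mathbb P(S>x)\sim x^{-a}$ with $a>1$, fixed points exist exactly when $a>2$. If $\mathbb P(S>x)\sim x^{-2}(\log x)^{-b}$, they exist exactly when $b>3/2$, whereas (1.1) requires $b>2$. For $1<b\le3/2$, the service times have finite variance, so a single station with Poisson input has finite mean waiting time. Nevertheless, the queue has no ergodic fixed point with mean in $(\mu,\infty)$, and every AMS stream as in Theorem 7.2 condenses.
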